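\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\av}{\operatorname{av}}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{Def}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Concentration below the square-root scale]{Concentration below the square-root scale for directed polymer with unbounded jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{directed polymer, first passage percolation, fluctuation exponent}
\subjclass[2020]{Primary 60K37; secondary 60K35, 82D30}

\begin{abstract}
We consider the directed polymer with unbounded jumps in a Bernoulli environment and the associated first passage percolation. We prove that the free energy and the passage time differ from their linear asymptotics by at most order $n^{1/2-\epsilon}$, where $\epsilon>0$ depends only on the dimension and the jump exponent. The result holds in every dimension, for every density of obstacles, and includes hard obstacles. Nothing is assumed about the limit shape. The main step shows that near equality in the Efron--Stein inequality would force polymers to meet, and hence to stay in a tube that is too narrow.
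\end{abstract}
\maketitle

\section{Introduction}
The models of this paper were introduced by Comets, Fukushima, Nakajima and Yoshida \cite{CFNY}. Nakajima \cite{Nak} proved that, for every $\delta>0$, the random and the non-random fluctuations of the passage time and of the free energy are at most $n^{1/2+\delta}$. We replace this by $n^{1/2-\epsilon}$. In particular, the fluctuation exponent is strictly less than $1/2$.

For first passage percolation (FPP) on $\Z^d$, such a power saving was asked for by Kesten \cite{Kes}. The method of Benjamini, Kalai and Schramm \cite{BKS} gives the scale $\sqrt{n/\log n}$; see \cite{DHS} for FPP and \cite{AZ} for nearest-neighbour polymers. Recently Basu, Sidoravicius and Sly \cite{BSS} in the plane, and Armstrong and Bou-Rabee \cite{AB} in all dimensions, obtained a power saving for rotationally invariant FPP, where the limit shape is a ball. A lattice version announced in \cite{AB} requires an unverified curvature condition. Our models have only the symmetries of the lattice, and the proof does not use curvature.

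\subsection{Setting of models}
Fix $d\ge1$ and $\alpha,c_2>0$. We write $|\cdot|$ for the $\ell^1$ norm. Let $(X,P)$ be the random walk on $\Z^d$ from the origin with step distribution $c_1\exp\{-c_2|z|^\alpha\}$. Under $Q$, let $\eta(t,x)$, $(t,x)\in\N\times\Z^d$, be independent Bernoulli variables with mean $p\in(0,1)$. A site with $\eta=0$ is \emph{open}. Put
\[
H_n^\eta=\sum_{t=1}^n\eta(t,X_t),\qquad Z_n^{\eta,\beta}=P[e^{\beta H_n^\eta}],\qquad Z_n^{\eta,-\infty}=P(H_n^\eta=0).
\]
Let $s_p=(\log\frac1p)^{1/d}$ and $\omega_p=\{(t,s_px):\eta(t,x)=0\}$. Let $\omega_1$ be the unit Poisson process on $\N\times\R^d$. The passage time is
\[
T_n(\omega_p)=\min\Big\{\sum_{t=1}^n|x_t-x_{t-1}|^\alpha:\ x_0=0,\ (t,x_t)\in\omega_p\text{ for }1\le t\le n\Big\}.
\]
The limits $\varphi(p,\beta)=\lim\frac1nQ[\log Z_n^{\eta,\beta}]$ and $\mu_p=\lim\frac1nQ[T_n(\omega_p)]$ exist \cite{CFNY}. We denote the $L^q(Q)$ norm by $\|\cdot\|_q$.

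\subsection{Main results}
We begin with FPP.

\begin{thm}\label{thm:FPP}
There exist $\epsilon,\lambda,c,C>0$, depending only on $d$ and $\alpha$, such that for all $p\in(0,1]$, $n\in\N$ and $t\ge0$,
\[
Q\big(|T_n(\omega_p)-n\mu_p|>t\,n^{\frac12-\epsilon}\big)\le C\exp\{-ct^\lambda\}.
\]
\end{thm}

Integrating the tail gives the following.

\begin{cor}
Uniformly in $p\in(0,1]$,
\[
\Var T_n(\omega_p)\le Cn^{1-2\epsilon},\qquad |Q[T_n(\omega_p)]-n\mu_p|\le Cn^{\frac12-\epsilon}.
\]
\end{cor}

For the polymer we also allow $p\uparrow1$, which is excluded in \cite{Nak}. The factor $(1-p)^{-\alpha/d}$ below is the order of $\varphi(p,-\infty)$ in this limit.

\begin{thm}\label{thm:FE}
There exist $\epsilon,\lambda>0$, depending only on $d$ and $\alpha$, with the following property. For every $\beta_0\in\R$ there are $c,C>0$ such that for all $p\in(0,1)$, $\beta\in[-\infty,\beta_0]$, $n\in\N$ and $t\ge0$,
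\[
Q\big(|\log Z_n^{\eta,\beta}-n\varphi(p,\beta)|>t\,(1-p)^{-\alpha/d}n^{\frac12-\epsilon}\big)\le C\exp\{-ct^\lambda\}.
\]
\end{thm}

\begin{remark}
We do not determine the true exponent. For $d=1$ it is expected to be $1/3$, at least when $\alpha>1$; see the simulations in \cite{Fuk}. Our $\epsilon$ is small and we do not compute it.
\end{remark}

\begin{remark}
Induction on scales was used for this purpose in \cite{BSS}. From \cite{AB} we follow the scheme of inducting on an explicit scale, controlling the mean at the same time, and interpolating between a small variance and bounded higher moments. Defining a transversal scale through cheap displacements goes back to \cite{AZ}, and the use of translates to \cite{BKS}. A choice of scale by orthogonal decomposition appears in \cite{Cha}. What replaces curvature here is an induction over boundary conditions, together with Lemmas~\ref{lem:doubling} and~\ref{lem:key}. The latter uses a concave form of the van den Berg--Kesten inequality \cite{BK} instead of hypercontractivity. See \cite{GHZ} for other positive temperature versions of that inequality.
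\end{remark}

\subsection{Organization of the paper}
Section~\ref{sec:bdd} proves the bound for a polymer in an arbitrary bounded i.i.d.\ environment. The key lemma is in Section~\ref{sec:key}. Section~\ref{sec:main} reduces Theorems~\ref{thm:FPP} and~\ref{thm:FE} to this case.

\section{Proof of the concentration in a bounded environment}\label{sec:bdd}
Let $N\ge2$ and $L\ge1$ be integers, $\kappa\in(0,1]$ and $0<\tau\le(\log NL)^{-2}$. Under $Q$, let $V(t,x)$, $(t,x)\in\Z\times\Z^d$, be i.i.d.\ with values in $[0,1]$. In this section all jumps of a path $\pi$ in $\Z^d$ have length at most $L$. The energy of a path on $[s,t]$ is
\[
\mathcal E(\pi)=\sum_{j=s+1}^t\big(\kappa|\pi_j-\pi_{j-1}|^\alpha+V(j,\pi_j)\big).
\]
Put $\Psi_k=-\tau\log\sum e^{-\mathcal E(\pi)/\tau}$, the sum being over paths on $[0,k]$ with $\pi_0=0$.

\begin{thm}\label{thm:bdd}
There exist $\chi<1/2$ and $C$, depending only on $d$ and $\alpha$, such that in each of these models, for some $\mu\in\R$,
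\[
\|\Psi_k-k\mu\|_q\le CqN^\chi\qquad\text{for all }k\le N,\ q\ge2 .
\]
\end{thm}

\subsection{The induction hypothesis}
Constants $c,C$ depend only on $d,\alpha$. So do five constants $\Lambda,M,\delta,M',\gamma$, which will be fixed in this order; until $\gamma$ is fixed, $c$ and $C$ do not depend on it. Finally we choose a small $\theta>0$, on which no constant depends until the induction is complete. Set
\[
\chi=\tfrac12-\tfrac{\theta}{40},\qquad r_0=\theta^{-3},\qquad A=\exp\{\theta^{-4}\},\qquad \sigma_m=Am^\chi .
\]
We may assume $N\ge A$, because $|\Psi_k|\le Ck$. Then $C\tau\log(NL)\le1$ for any fixed $C$. A \emph{scale} is a power of two, and in this section $m,n,\ell$ denote scales.

Define
\[
D(s,x;t,y)=-\tau\log\sum_{\pi_s=x,\ \pi_t=y}e^{-\mathcal E(\pi)/\tau}-(t-s)\mu,\qquad a(k,x)=Q[D(0,0;k,x)].
\]
These are infinite if there is no such path. The function $D$ satisfies the triangle inequality, so $a$ is subadditive in $(k,x)$. We choose $\mu\in[-1,1]$ by Fekete's lemma, so that $0\le a(k,0)=o(k)$. The function $a(k,\cdot)$ is invariant under the symmetries of $\Z^d$, and therefore $2a(k,x)\ge a(2k,0)\ge0$. Whenever the terms are finite,
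\begin{equation}\label{eq:trivial}
\begin{gathered}
|D(0,0;k,x)-a(k,x)|\le k,\qquad D(0,0;k,x)\ge-2k,\\
a(k,0)\le2k,\qquad \big|D(0,0;1,z)-\kappa|z|^\alpha\big|\le2 .
\end{gathered}
\end{equation}
For $h\ge\sigma_m$ put
\[
W(m,h)=\max\{|x|:\ a(k,x)\le h\text{ for some }1\le k\le m\},\qquad w_m=W(m,\sigma_m),
\]
and let $w_m=w_1$ for $m<1$. We have $w_1\ge1$. Since $\sigma_{8m}\ge2\sigma_m$, subadditivity gives
\begin{equation}\label{eq:grow}
w_{8m}\ge2w_m .
\end{equation}

\begin{Def}
A \emph{capped free energy} of length $k$ is a random variable
\[
G=-\tau\log\Big(e^{-g/\tau}+\sum_{x,y}e^{-(f(x,y)+D(0,x;k,y))/\tau}\Big),
\]
where $g\in\R$ and $f:\Z^d\times\Z^d\to\R\cup\{\infty\}$ is finite at only finitely many pairs. For $u\ge1$ and $r\ge0$, we write $G\in\mathcal C(m,u,r)$ if $k\le m$, $f\ge g-u\sigma_m$, and $f(x,y)=\infty$ for all $x$ outside some ball of radius $e^rw_{m/8}$.
\end{Def}

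We regard $e^{-g/\tau}$ as the weight of an additional \emph{empty path}, which visits no site. Thus $G$ comes with a Gibbs measure on paths. Given the environment outside a time interval, $G$ is a capped free energy on that interval, and its Gibbs measure is the corresponding marginal. Changing one time layer of $V$ changes $G$ by at most $1$.

Write $D_\pi(s,t)=D(s,\pi_s;t,\pi_t)$. A nonempty path is \emph{regular} if $f(\pi_0,\pi_k)+D_\pi(0,k)\le G+1$ and
\begin{equation}\label{eq:reg}
D_\pi(s,t)+D_\pi(t,t')\le D_\pi(s,t')+1\qquad\text{for all }s<t<t'.
\end{equation}
Given $\pi_s$ and $\pi_{t'}$, each value of $\pi_t$ violating \eqref{eq:reg} has Gibbs probability at most $e^{-1/\tau}$. The same bound holds for each pair of endpoints violating the first condition. Hence, for $G\in\mathcal C(m,u,r)$ with $m\le N^2$ and $r\le r_0$, the nonempty irregular paths have mass at most $(NL)^Ce^{-1/\tau}\le1/N$. For the same reason, if $k\le N^2$ and $a(k,x)<\infty$, some path from $(0,0)$ to $(k,x)$ satisfies \eqref{eq:reg}.

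We prove the following two statements for all scales $m\le N^2$:
\begin{align}
&a(k,0)\le\sigma_m&&\text{for }k\le m,\label{H1}\\
&\|G-Q[G]\|_q\le\gamma\,q^{3/4}u^\theta(1+\theta r)^2\sigma_m&&\text{for }G\in\mathcal C(m,u,r),\ q\ge2.\label{H2}
\end{align}
Put $m_0=MM'$. Both statements hold for $m\le64m_0$, since $A$ is large. \emph{From now on we fix a scale $n$ with $64m_0<n\le N^2$ and assume \eqref{H1} and \eqref{H2} for all $m<n$.} By Markov's inequality, \eqref{H2} implies that for $b\in\R$ and $x\ge0$,
\begin{equation}\label{eq:two}
\min\big\{Q(G\ge b),\ Q\big(G\le b-x\gamma u^\theta(1+\theta r)^2\sigma_m\big)\big\}\le Ce^{-cx^{4/3}}.
\end{equation}

\subsection{The transversal scale}

\begin{lem}\label{lem:p2p}
Let $k\le m<n$, $D=D(0,0;k,x)$ and $a=a(k,x)<\infty$. Then
\[
Q(|D-a|\ge t)\le C\exp\{-ct/(\gamma\sigma_m)\}\qquad\text{for }t\ge a/2 .
\]
\end{lem}
\begin{proof}
Let $b$ be a median of $D$. Take $g=b+t$, and let $f$ be $0$ at $(0,x)$ and infinite elsewhere. The resulting $G$ is within $1$ of $D\wedge(b+t)$ and lies in $\mathcal C(m,u,0)$ with $u=1+(b_++t)/\sigma_m$. Since $\frac43(1-\theta)\ge1$, \eqref{eq:two} gives
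\[
Q(|D-b|\ge t)\le C\exp\{-ct/(\gamma\sigma_m)\}\qquad\text{for }t\ge b_+/10 .
\]
Integrating, $|a-b|\le b_+/10+C\gamma\sigma_m$, and so $b_+\le\frac{10}9a+C\gamma\sigma_m$. If $t\ge a/2$ and $t/(\gamma\sigma_m)$ is large, then $t/2$ exceeds both $|a-b|$ and $b_+/10$, and the claim follows. For bounded $t/(\gamma\sigma_m)$ it is trivial.
\end{proof}

Let $\alpha'=\alpha\wedge1$, and fix $\Lambda\ge2$ such that
\begin{equation}\label{eq:Lambda}
R^{\alpha'}/24>5+\log(4+R)\qquad\text{for all }R\ge\Lambda .
\end{equation}

\begin{lem}\label{lem:fill}
There is a scale $M$ with the following property. If $M\le\ell<n/2$ and $w_{2m}\le\Lambda w_m$ for all $m<\ell$, then $a(k,z)\le3\sigma_\ell$ whenever $\ell\le k\le2\ell$ and $|z|\le w_{\ell/M}$.
\end{lem}
\begin{proof}
For each $m\le\ell/M$, take a displacement attaining $w_m$ and follow it by its reflection about the axis of its largest coordinate. This gives an integer $v_m\in[2w_m/d,2w_m]$ and a time $j\le2m$ with $a(j,\pm v_me_i)\le2\sigma_m$ for every $i$.

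Divide each coordinate of $z$, with remainder, successively by $v_{\ell/M},\dots,v_2,v_1$. Every quotient is at most $d\Lambda$ in absolute value. The last remainder is smaller than $2w_1$. It can be covered in two steps of cost at most $\sigma_1$ each, because $a(1,x)$ is an increasing function of $|x|$. Summing geometric series, we get $a(k',z)\le C\sigma_{\ell/M}$ for some $k'\le C\ell/M$. For large $M$ we have $k'<\ell$ and $a(k',z)\le\sigma_\ell$. Finally $a(k-k',0)\le2\sigma_\ell$ by \eqref{H1}.
\end{proof}

The constant $\delta\le1/16$ will be specified in Section~\ref{sec:nonrandom}. Choose a scale $M'$ with $6(M')^{-1/3}\le\delta/2$. Let $m_0\le m\le n/8$, and suppose that $w_{2m'}\le\Lambda w_{m'}$ for all scales $m'<m$. We derive a lower bound on $D$ which holds for all endpoints at once.

Put $\ell=m/M'$ and $\varrho=\max\{1,\lfloor w_{m/m_0}/d\rfloor\}$, so that $w_m\le C\varrho$. Suppose $0<t-s\le2m$ and $D(s,x;t,y)<\infty$. Let $\bar s\in(s-2\ell,s-\ell]$ and $\bar t\in[t+\ell,t+2\ell)$ be multiples of $\ell$. Let $\bar x,\bar y$ be points of $\varrho\Z^d$ nearest to $x,y$. We call $(\bar s,\bar x;\bar t,\bar y)$ the \emph{net pair} and set $\bar a=a(\bar t-\bar s,\bar y-\bar x)$. Note that
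\begin{equation}\label{eq:net}
\bar t-\bar s\le t-s+m/2,\qquad |\bar x-x|,\ |\bar y-y|\le w_{m/m_0}/2 .
\end{equation}
Let $\mathcal G_I$ be generated by the layers with times in $I$. For each net pair define
\[
Y=\big(\tfrac12\bar a-D(\bar s,\bar x;\bar t,\bar y)\big)_+,\qquad Y^*=\sup_{s'<t'}Q[Y\mid\mathcal G_{(s',t']}].
\]
Bound $D(\bar s,\bar x;\bar t,\bar y)$ by the triangle inequality through $(s,x)$ and $(t,y)$, and condition on $\mathcal G_{(s,t]}$. By Lemma~\ref{lem:fill}, the two added pieces contribute at most $6\sigma_\ell$. Hence
\begin{equation}\label{eq:ext}
D(s,x;t,y)\ge\tfrac12\bar a-Y^*-\tfrac12\delta\sigma_m .
\end{equation}
Conditioning on $\mathcal G_{(s',t']}$ amounts to conditioning on $\mathcal G_{(-\infty,t']}$ and then on $\mathcal G_{(s',\infty)}$. Two applications of Doob's inequality thus give $\|Y^*\|_q\le4\|Y\|_q$ for $q\ge2$. By Lemma~\ref{lem:p2p} at scale $4m$, $Q[Y^q]\le e^{-c\bar a/(\gamma\sigma_m)}(Cq\gamma\sigma_m)^q$. Therefore
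\begin{equation}\label{eq:Ytail}
Q(Y^*\ge v)\le C\exp\{-c(\bar a+v)/(\gamma\sigma_m)\}\qquad\text{for }v\ge\gamma\sigma_m .
\end{equation}

\begin{lem}\label{lem:doubling}
If $\gamma$ is small, then $W(2m,2h)\le\Lambda W(m,h)$ for all $m\le n/8$ and $h=2^j\sigma_m$, $j=0,1,\dots$. In particular $w_{2m}\le\Lambda w_m$.
\end{lem}
\begin{proof}
We use induction on $m$ and, for fixed $m$, on $j$. Write $W=W(m,h)$. Suppose that $a(k,z)\le2h$ for some $k\le2m$ and $|z|>\Lambda W$. We claim that with positive probability $D(0,0;k,z)\le4h$ and, for all $0\le s<t\le k$:
\begin{enumerate}
\item $D(s,x;t,y)\ge-h/16$ if $|x|,|y|\le2\Lambda W$;
\item $D(s,x;t,y)\ge h/4$ if moreover $t-s\le\lceil m/2\rceil$ and $|y-x|>2W$;
\item $D(s,x;k,z)\ge-h\log(4+|x|/W)$ for every $x$.
\end{enumerate}
For $m<m_0$ all this holds surely, by \eqref{eq:trivial} and the definition of $W$. Let $m\ge m_0$. In (2) we have $\bar a>h$ by \eqref{eq:net}. So by \eqref{eq:ext} it is enough that $Y^*\le h/32$ for the net pairs in (1), and that $Y^*\le\frac h2\log(3+|\bar x|/W)$ for those in (3). By induction $W\le C\Lambda^j\varrho$, so a ball of radius $RW$, $R\ge1$, contains at most $C(R\Lambda^j)^d$ points of $\varrho\Z^d$. By \eqref{eq:Ytail} and Lemma~\ref{lem:p2p}, the total probability of failure is at most $C\Lambda^{2dj}e^{-c2^j/\gamma}$. For small $\gamma$ this is less than $1$ for every $j$.

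Fix such an environment and a path $\pi$ from $(0,0)$ to $(k,z)$ satisfying \eqref{eq:reg}. Let $t_*$ be the first time with $|\pi_{t_*}|>\Lambda W$, and put $R=|\pi_{t_*}|/W$. We cut $[0,t_*]$ into pieces. Each jump longer than $W$ is a piece by itself. Denote the lengths of these jumps by $\rho_i(W+1)$, $1\le i\le J$, so $\rho_i\ge1$. We also cut at the multiples of $\lceil m/2\rceil$. At most $J+4$ stretches remain. Cut each greedily into \emph{long} pieces, with displacement in $(2W,3W]$, and at most one leftover piece, with displacement at most $2W$. If there are $J'$ long pieces, then $R\le8+3J'+4\sum\rho_i$, whence
\[
R^{\alpha'}\le8+3J'+4\sum_i\rho_i^{\alpha'}.
\]
If $J>0$, then $W+1\le L$ and $a(1,(W+1)e_1)>h$, so $\kappa(W+1)^\alpha>h-2$. The $i$th large jump therefore has $D\ge\frac h2\rho_i^{\alpha'}$. Apply (2) to the long pieces, (1) to the leftover pieces and (3) to $[t_*,k]$. By \eqref{eq:reg} we lose at most $1$ at each cut, and so
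\begin{align*}
4h&\ge\frac h8J'+\frac h4\sum_i\rho_i^{\alpha'}-\frac h2-h\log(4+R)\\
&\ge h\Big(\frac{R^{\alpha'}}{24}-1-\log(4+R)\Big).
\end{align*}
This contradicts \eqref{eq:Lambda}.
\end{proof}

Let $\nu=1/\log_2\Lambda\le1$. The lemma gives $W(m,2^j\sigma_m)\le\Lambda^jw_m$, and hence $(|x|/w_m)^\nu\le1+2a(k,x)/\sigma_m$ for $k\le m\le n/8$. Using this at scale $2m$ with \eqref{eq:net}, we obtain for $m_0\le m\le n/16$ and $t-s\le m$ that
\begin{equation}\label{eq:cost}
(|y-x|/w_m)^\nu\le C(1+\bar a/\sigma_m).
\end{equation}
This constant does not depend on $\delta$.

\subsection{Non-random fluctuation}\label{sec:nonrandom}
Let $m_0\le m\le n/16$. We call $((i-1)m,im]$ the $i$th \emph{slab}. For $z\in\Z^d$, let $X_i(z)$ be the least nonnegative number such that
\begin{equation}\label{eq:X}
D(s,x;t,y)\ge\tfrac12\bar a-\delta\sigma_m\big(X_i(z)+\log(e+|x/w_m-z|)\big)
\end{equation}
for all $(i-1)m\le s<t\le im$ and all $x,y$. It depends only on the $i$th slab. If $X_i(z)>v\ge0$, then by \eqref{eq:ext} some net pair has $Y^*>\delta\sigma_m(v+\frac14\log(e+|\bar x/w_m-z|))$. Sum \eqref{eq:Ytail} over net pairs, using \eqref{eq:cost} for the sum over $\bar y$. For small $\gamma$ the result is at most $e^{-2v}$. We now fix $\gamma$, and obtain
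\begin{equation}\label{eq:expX}
Q[e^{X_i(z)}]\le2 .
\end{equation}

Consider paths on $[0,k]$ starting in a given finite set. Put $J=\lceil k/m\rceil$, $t_i=im\wedge k$ and $z_i=\lfloor\pi_{t_i}/w_m\rfloor$, and let $\mathcal Z$ be the set of possible $z_0$. Write $D_i=D_\pi(t_{i-1},t_i)$ and $X_i=X_i(z_{i-1})$, and let $\bar a_i$ be the value of $\bar a$ for this piece. Choose $C_d$ with $2\sum_z(2+|z|)^{-C_d}\le1$ and set
\[
\Xi=\sup_{z_0\in\mathcal Z,\ z_1,\dots,z_J\in\Z^d}\Big(\sum_{i=1}^J\big[X_i(z_{i-1})-C_d\log(2+|z_i-z_{i-1}|)\big]\Big)_+ .
\]
Bounding the supremum of the exponentials by their sum, and using the independence of the slabs, we get $Q[e^\Xi]\le1+\#\mathcal Z$. By \eqref{eq:cost} there is $C_*\ge1$, independent of $\delta$, such that every path satisfies
\begin{equation}\label{eq:sumX}
\sum_i\big(X_i+\log(e+d)\big)\le\Xi+C_*\sum_i(1+\bar a_i/\sigma_m).
\end{equation}
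Our choice of $\delta$ is $1/(512C_*)$. Then \eqref{eq:X} gives
\begin{equation}\label{eq:sumD}
\sum_iD_i\ge\frac14\sum_i\bar a_i-\delta\sigma_m(C_*J+\Xi).
\end{equation}

\begin{proof}[Proof of \eqref{H1} at scale $n$]
Take $m=n/32$ and $b=\min_xa(m+2\ell,x)$, where $\ell=m/M'$. For paths from $(0,0)$ to $(Jm,0)$ we have $\bar a_i\ge b$, and there are at most $e^{J/\tau}$ sequences $(\pi_{t_i})_i$. Hence \eqref{eq:sumD} gives
\[
a(Jm,0)\ge J(b/4-\delta C_*\sigma_m-1)-\sigma_m .
\]
Letting $J\to\infty$, we find $b\le\sigma_m/128+4$. By reflection, $a(2m+4\ell,0)\le2b$. Any $k\le n$ is a sum of at most $16$ copies of $2m+4\ell$ and a remainder smaller than $4m$. Thus $a(k,0)\le32b+\sigma_{n/8}\le\sigma_n$.
\end{proof}

\subsection{A moment bound}
In this subsection and the next, $G\in\mathcal C(n,u,r)$ has length $k$, and $r\le r_0$. We write $\Theta=(1+\theta r)^2$. We use slabs of length $m=n/K$, where
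\begin{equation}\label{eq:K}
K\ge\max\{u^2,e^{1/\theta}\},\qquad m\ge m_0 .
\end{equation}
The \emph{size} of a nonempty path in slab $i$ is
\[
\mathsf s_i=\frac{|D_i|}{\sigma_m}+\max_{t_{i-1}\le t\le t_i}\Big(\frac{|\pi_t-\pi_{t_{i-1}}|}{w_m}\Big)^\nu .
\]
The empty path has size zero.

\begin{lem}\label{lem:size}
There is a random variable $S\ge K$ with $\|S\|_q\le C(K+q)$ for all $q\ge1$, such that $\sum_i\mathsf s_i\le S$ for every regular path.
\end{lem}
\begin{proof}
Since $G\le g$, a regular path has $D_\pi(0,k)\le u\sigma_n+1$. So $\sum_iD_i\le2K\sigma_m$ by \eqref{eq:reg} and \eqref{eq:K}. Now \eqref{eq:sumD} and \eqref{eq:sumX} give $\sum_iX_i\le C(K+\Xi)$. As $D_i\ge-\sigma_m(X_i+C)$, the same bound holds for $\sum_i|D_i|/\sigma_m$. If $t$ lies in slab $i$ and $R=|\pi_t-\pi_{t_{i-1}}|/w_m$, then \eqref{eq:reg}, \eqref{eq:X} and \eqref{eq:cost} give
\[
D_i+1\ge\sigma_m\big(cR^\nu-2X_i-C-\log(e+d+R)\big).
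\]
Hence $R^\nu\le C(1+X_i+|D_i|/\sigma_m)$, and we may take $S=C(K+\Xi)$. The moment bound holds because $\log\#\mathcal Z\le C(r+\log K)\le CK$ by Lemma~\ref{lem:doubling}.
\end{proof}

The boundary conditions produced by conditioning need not belong to a class $\mathcal C(m,u,r)$ with small $u$ and $r$. The next lemma shows that only the paths actually used matter.

\begin{lem}\label{lem:resample}
Let $m<n$. Let $F$ be any capped free energy of length $j\le m$, and let $F'$ be an independent copy. Let $U\ge1$, and let $\mathcal B$ be a ball of radius $e^\rho w_{m/8}$, $\rho\ge0$. Let $E$ be the event that the Gibbs measure of $F$ gives mass at least $1/4$ to the paths which are empty or satisfy $\pi_0\in\mathcal B$ and $D_\pi(0,j)\le U\sigma_m$. Then, with $\varpi=\sigma_mU^\theta(1+\theta\rho)^{2+4\theta}$,
\[
Q(E,\ F'-F>x\varpi)\le Ce^{-cx}\qquad\text{for }x\ge0.
\]
\end{lem}
\begin{proof}
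For $b\in\R$ and $y\ge1$, define $F_{b,y}$ by modifying $F$ as follows. Add $e^{-b/\tau}$ to the weight of the empty path. Delete all endpoint pairs which start outside $\mathcal B$ or have $f<b-2y\varpi-U\sigma_m$. Then $F_{b,y}\in\mathcal C(m,u',\rho)$ with $u'=U+2y\varpi/\sigma_m\le3yU(1+\theta\rho)^4$. Thus $(u')^\theta(1+\theta\rho)^2\sigma_m\le Cy^\theta\varpi$.

If $F\ge b$, then $F_{b,y}\ge b-1$. On the event $E_y=E\cap\{b-2y\varpi\le F<b-y\varpi\}$, none of the paths in the definition of $E$ is deleted, because $f+D\ge F$ for every pair. Hence $F_{b,y}\le b-y\varpi+1$ on $E_y$. By \eqref{eq:two},
\[
\min\{Q(F\ge b),Q(E_y)\}\le C'e^{-cy}.
\]
For large $x$, choose $b$ with $Q(F>b)\le2C'e^{-cx}\le Q(F\ge b)$. Then $Q(E_y)\le C'e^{-cy}$ for all $y\ge x$. The probability in question is at most $Q(F'>b)+\sum_{i\ge0}Q(E_{2^ix})\le Ce^{-cx}$.
\end{proof}

Let $G^{(i)}$ be $G$ with slab $i$ resampled. Let $U_i$ be $1$ plus twice the Gibbs expectation of $\mathsf s_i1_{\{\pi\text{ regular}\}}$. Then $\sum_iU_i\le3S$.

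\begin{lem}\label{lem:diff}
We have $(G^{(i)}-G)_+\le\xi_i\,\Theta\sigma_m(U_iS^{1/40})^\theta$, where $\xi_i\ge0$ satisfies $Q(\xi_i>x)\le Ce^{-cx}$ conditionally on the environment outside slab $i$.
\end{lem}
\begin{proof}
The paths which are empty, or regular with $\mathsf s_i\le U_i$, have Gibbs mass at least $1/4$. A regular path enters slab $i$ within distance $e^rw_{n/8}+S^{1/\nu}w_m\le e^rS^{C}w_{m/8}$ of the centre of the starting ball of $G$.

Condition on the other slabs. For integers $1\le j\le l$, let $E_{j,l}$ be the event of Lemma~\ref{lem:resample} with this centre, $U=e^{j/\theta}$ and $\rho=r+Cl/\theta$. Since $(1+\theta r_0)^{4\theta}\le C$, we have $\varpi\le C\Theta\sigma_me^jl^3$. By a union bound, the variable
\[
\sup_{j\le l}\frac{1_{E_{j,l}}(G^{(i)}-G)_+}{\Theta\sigma_me^jl^4}
\]
has a tail of the required form. The event $E_{j,l}$ occurs for $j=1+\lfloor\theta\log U_i\rfloor$ and $l=1+\lfloor\theta\log3S\rfloor$, and for these values $e^jl^4\le C(U_iS^{1/40})^\theta$.
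\end{proof}

\begin{lem}\label{lem:moment}
For all $q\ge2$, $\|G-Q[G]\|_q\le Cq^{2/3}u^{\theta/2}\Theta\sigma_n$.
\end{lem}
\begin{proof}
Let $K$ be the least scale with $K\ge e^{1/\theta}(uq)^{10}$. Then $K^{\theta/20}\le C(uq)^{\theta/2}$. If $n<m_0K$, the Azuma--Hoeffding inequality bounds the norm by $C\sqrt{qn}\le C\sqrt q\,K^{\theta/40}\sigma_n$, which suffices.

Otherwise \eqref{eq:K} holds. Let $\Delta_i$ be the martingale differences of $G$ along the slabs, and let $\mathcal G_i$ be the filtration. We use the inequality \cite[Theorem 4.1]{Pin}
\begin{equation}\label{eq:Pin}
\Big\|\sum_i\Delta_i\Big\|_q\le C\sqrt q\,\Big\|\sum_iQ[\Delta_i^2|\mathcal G_{i-1}]\Big\|_{q/2}^{1/2}+Cq\,\big\|\max_i|\Delta_i|\big\|_q ,
\end{equation}
and the dual form of Doob's inequality, $\|\sum_iQ[Z_i|\mathcal G_{i-1}]\|_q\le q\|\sum_iZ_i\|_q$ for $Z_i\ge0$. Take $Z_i=U_iS^{1/40}$. By exchangeability, Lemma~\ref{lem:diff} and H\"older's inequality,
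\[
Q[\Delta_i^2|\mathcal G_{i-1}]\le2Q[(G^{(i)}-G)_+^2|\mathcal G_{i-1}]\le C\Theta^2\sigma_m^2\,Q[Z_i|\mathcal G_{i-1}]^{2\theta}.
\]
By concavity and Lemma~\ref{lem:size}, the first term of \eqref{eq:Pin} is at most
\[
C\sqrt{qK}\,\Theta\sigma_m\Big(\frac qK\Big\|\sum_iZ_i\Big\|_q\Big)^\theta\le Cq^{\frac12+\theta}K^{\frac12+\frac\theta{40}}\Theta\sigma_m .
\]
The second term is at most
\[
CqK^{1/4}\max_i\|\Delta_i\|_{2q}\le Cq^2K^{\frac14+2\theta}\Theta\sigma_m\le C\sqrt K\,\Theta\sigma_m .
\]
Since $\sqrt K\sigma_m=K^{\theta/40}\sigma_n$, the lemma follows.
\end{proof}

\subsection{Key lemma (The variance is small)}\label{sec:key}
Lemma~\ref{lem:moment} gives \eqref{H2} when $q$ or $u^\theta$ is large. In the remaining case we need a real gain.

\begin{lem}\label{lem:key}
For any $C_0,\zeta>0$, the following holds when $\theta$ is small enough in terms of $d,\alpha,C_0,\zeta$. If $u^\theta\le C_0$, then $\Var G\le\zeta^2\Theta^2\sigma_n^2$.
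\end{lem}

The idea is as follows. If the lemma fails, then at some scale the Efron--Stein inequality is nearly an equality. The free energy is then nearly a sum of independent contributions of thin slabs, and it is nearly Gaussian. This forces two polymers to meet wherever their environments agree. Consequently the polymer stays in a deterministic tube much narrower than $w_m$. There is room for many independent translates of this tube, and the best of them violates the lower bound \eqref{eq:X}.

\begin{proof}
Suppose that there are counterexamples along a sequence $\theta\to0$. All limits and $o(1)$ terms refer to this sequence. In this proof $c$ and $C$ may depend on $C_0$ and $\zeta$. They do not depend on a scale $J$ and a number $h\ge1$, which are fixed along the sequence and will be chosen at the end.

\smallskip\noindent\emph{Step 1: a nearly additive slab.}
Let $K_1$ be the least scale with $K_1\ge\max\{u^2,e^{1/\theta}\}$. Then $K_1\le e^{C/\theta}$. We have $n\ge m_0K_1^2$, since otherwise $|G-Q[G]|\le n=o(A)$. For scales $m\in[n/K_1^2,n/K_1]$, put $\hat\sigma_m=\Theta\sigma_n\sqrt{m/n}$. In this range $c\Theta\sigma_m\le\hat\sigma_m\le\Theta\sigma_m$, and Lemma~\ref{lem:diff} gives
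\begin{equation}\label{eq:L4}
\|G^{(i)}-G\|_4\le C\hat\sigma_m .
\end{equation}
Let $\mathcal I(m)=\sum_iQ[\Var_iG]$, where $\Var_i$ is the variance with respect to the $i$th slab of length $m$. By the Efron--Stein inequality, $\mathcal I$ is nonincreasing and
\[
\zeta^2\Theta^2\sigma_n^2\le\Var G\le\mathcal I(m)\le C\Theta^2\sigma_n^2 .
\]
Our range contains at least $1/\theta$ scales. So, with $J'=2^{\lfloor\theta^{-1/2}\rfloor}$, there is $m$ such that $m$ and $m/J'$ lie in the range and $\mathcal I(m/J')-\mathcal I(m)=o(\Theta^2\sigma_n^2)$. We call the slabs of length $m/J'$ \emph{thin slabs} and index them by $i$. We call those of length $m/J$ \emph{blocks} and index them by $j$.

Choose one of the $n/m$ slabs of length $m$ uniformly, and sample the environment outside it. The conditional variance $\varsigma^2$ of $G$ has mean at least $\zeta^2\hat\sigma_m^2$ and second moment at most $C\hat\sigma_m^4$. So $\varsigma\ge c\hat\sigma_m$ with probability at least $c$. Apply Markov's inequality to the conditional Efron--Stein deficit, to the fourth moments in \eqref{eq:L4}, and to the sizes in Lemma~\ref{lem:size}. We can then fix a slab contained in $(0,k]$ and an environment outside it such that, conditionally, $\varsigma\ge c\sigma_m\to\infty$ and
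\begin{gather}
\sum_iQ[\Var_iG]-\varsigma^2=o(\varsigma^2),\label{eq:deficit}\\
\sum_i\|G^{(i)}-G\|_4^4\le\frac{C\varsigma^4}{J'},\qquad\sum_j\|G^{(j)}-G\|_4^4\le\frac{C\varsigma^4}{J},\label{eq:fourth}\\
\mathbf P(\mathsf s>x)\le\frac Cx+o(1),\qquad\sum_j\mathbf P(\mathsf s_j>x)\le\frac{CJ}x+o(1)\quad(x>0).\label{eq:tight}
\end{gather}
The sums run inside the chosen slab. Here $\mathbf P$ is the joint law of the environment and a Gibbs sample, $\mathsf s$ is the size in the whole slab, and $\mathsf s_j$ is the size in block $j$, at scale $m/J$. From now on $G$ denotes this conditional capped free energy, and we take the slab to be $(0,m]$.

Let $\varsigma\phi_i$ be the conditional expectation of $G-Q[G]$ given thin slab $i$. For a union $I$ of thin slabs put $\Phi_I=\sum_{i\subset I}\phi_i$. In the Hoeffding decomposition, a component involving $l$ thin slabs is counted $l-1$ times on the left side of \eqref{eq:deficit}. Hence
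\begin{equation}\label{eq:add}
G=Q[G]+\varsigma(\Phi_{(0,m]}+\mathcal R),\qquad\|\mathcal R\|_2\to0 .
\end{equation}
By \eqref{eq:fourth}, $\sum_i\|\phi_i\|_4^4\to0$. Call an interval $I$ of thin slabs \emph{active} if $\Var\Phi_I$ stays bounded away from zero. An active interval can be split into any fixed number of intervals with asymptotically equal variances. By Lyapunov's theorem, the normalized sum over an active interval is asymptotically standard normal. We denote the standard normal tail by $\mathsf p(\cdot)$.

\smallskip\noindent\emph{Step 2: polymers meet.}
Let $V,V'$ be environments which agree on some thin slabs and are independent on the others. Let $\pi,\pi'$ be conditionally independent Gibbs samples in them. We claim that if $V=V'$ on an active interval $I$, then
\begin{equation}\label{eq:meet}
\mathbf P(\pi_t=\pi'_t\text{ for some }t\in I)\to1 .
\end{equation}
An empty path meets nothing. Let $\mathsf d$ be the probability of not meeting in $I$, given $V,V'$. Then $Z=\mathsf d\,e^{-(G(V)+G(V'))/\tau}$ is the total weight of the pairs which do not meet in $I$.

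Let $I'\subset I$ be active, and condition on both environments outside $I'$. Consider a site with time in $I'$, and its factor $\xi=e^{-V(t,x)/\tau}$. No pair counted in $Z$ uses this site twice, so $Z=A_0+A_1\xi+A_2\xi$, where $A_1,A_2\ge0$ correspond to the first and the second path. For a concave function $\psi$ and an independent copy $\xi'$, Jensen's inequality gives
\[
Q[\psi(A_0+A_1\xi+A_2\xi)]\le Q[\psi(A_0+A_1\xi+A_2\xi')].
\]
Do this site by site with $\psi(z)=1\wedge(z/z_0)$, and then drop the condition of not meeting. If $V''$ is $V'$ with $I'$ resampled, we get
\begin{equation}\label{eq:BK}
Q(Z\ge z_0)\le Q\big[1\wedge z_0^{-1}e^{-(G(V)+G(V''))/\tau}\big]
\end{equation}
for any $z_0>0$ determined by the environments outside $I'$.

Let $v^2=\Var\Phi_{I'}$ and $G^\circ=Q[G]+\varsigma\Phi_{(0,m]\setminus I'}$. Fix $y,\iota,\iota'>0$ and define $z_0$ by
\[
-\tau\log z_0=G^\circ(V)+G^\circ(V')+\varsigma(-2yv+\iota').
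\]
By \eqref{eq:add} and $\varsigma/\tau\to\infty$, the left side of \eqref{eq:BK} is at least $Q(\Phi_{I'}\le-yv,\ \mathsf d\ge\iota)-o(1)$. The right side is at most $Q(\Phi_{I'}(V)+\Phi_{I'}(V'')\le-2yv+2\iota')+o(1)$. Letting $\iota'\downarrow0$,
\[
\limsup Q(\Phi_{I'}\le-yv,\ \mathsf d\ge\iota)\le\mathsf p(\sqrt2y).
\]
Now split $I$ into $l$ active intervals. The corresponding sums are independent, so
\[
\limsup Q(\mathsf d\ge\iota)\le(1-\mathsf p(y))^l+l\,\mathsf p(\sqrt2y).
\]
Since $\mathsf p(\sqrt2y)/\mathsf p(y)\to0$ as $y\to\infty$, the right side can be made arbitrarily small. This proves \eqref{eq:meet}.

\smallskip\noindent\emph{Step 3: a narrow tube.}
Passing to a subsequence, we may assume that each block is active or has $\Var\Phi_j\to0$. Split an active block $j$ into two active intervals. Let $V,V'$ be independent, and let $V''$ equal $V$ up to the splitting time and $V'$ after it. By \eqref{eq:meet}, a sample $\pi''$ in $V''$ meets both $\pi$ and $\pi'$ inside the block, with probability tending to one.

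Put $R=h^{1/\nu}w_{m/J}$ and $p_j=\mathbf P(\mathsf s_j>h)$. With probability at least $1-3p_j-o(1)$, the path $\pi$ stays throughout the block within $5R$ of the point where $\pi'$ enters it. Since $\pi$ and $\pi'$ are independent, there is a deterministic ball $\mathcal B_j$ of radius $5R$ in which $\pi$ stays during block $j$ with at least this probability. The same argument, applied to the whole slab with a constant threshold in \eqref{eq:tight}, gives a ball $\mathcal B$ of radius $Cw_m$ with $\mathbf P(\pi_0\in\mathcal B)\ge9/10$.

Let $\tilde G_j$ be $G$ with the sites of block $j$ outside $\mathcal B_j$ resampled. If the paths staying in $\mathcal B_j$ have Gibbs mass at least $1/2$ both before and after resampling, then $|\tilde G_j-G|\le1$. This fails with probability at most $12p_j+o(1)$. Also $\|\tilde G_j-G\|_4\le2\|G^{(j)}-G\|_4$. Using the Cauchy--Schwarz inequality twice, with \eqref{eq:fourth} and \eqref{eq:tight}, we obtain
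\[
\sum_{j\text{ active}}\|\tilde G_j-G\|_2^2\le(Ch^{-1/2}+o(1))\,\varsigma^2 .
\]
For a thin slab $i$ in an active block $j$, let $\psi_i$ be the conditional expectation of $\phi_i$ given the sites in $\mathcal B_j$. In the other blocks let $\psi_i=0$. For an active block, the variables $\varsigma(\phi_i-\psi_i)$ are projections of $G-\tilde G_j$ onto mutually orthogonal subspaces. Hence
\begin{equation}\label{eq:local}
\sum_i\|\phi_i-\psi_i\|_2^2\le Ch^{-1/2}+o(1).
\end{equation}

\smallskip\noindent\emph{Step 4: the fluctuation is carried by $D$.}
We must exclude that the fluctuation of $G$ comes from the boundary function $f$. Split $(0,m]$ into consecutive intervals $I_1,I_2,I_3$ with $\Var\Phi_{I_l}\to1/3$. Let $V'$ be $V$ with $I_2$ resampled. By \eqref{eq:meet}, the samples $\pi,\pi'$ meet in both $I_1$ and $I_3$ with probability tending to one.

For such a pair, exchange the parts before the first meeting in $I_1$, and also the parts after the last meeting in $I_3$. This is a weight preserving involution which exchanges the two pairs of endpoints. Thus the Gibbs laws $\mathsf q,\mathsf q'$ of the endpoints in $V,V'$ have expected total variation distance $o(1)$. In particular $\mathsf q'(\pi_0,\pi_m)\ge\frac12\mathsf q(\pi_0,\pi_m)$ with probability tending to one. Since $\mathsf q=e^{-(f+D-G)/\tau}$, this implies
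\[
D_\pi(0,m)(V')\le D_\pi(0,m)(V)+G(V')-G(V)+1 .
\]
Put $\mathcal M=\min_{x\in\mathcal B,\,y}D(0,x;m,y)$. For a suitable $C$, the event
\[
E=\{\pi_0\in\mathcal B,\ D_\pi(0,m)(V)\le C\sigma_m,\ \Phi_{I_2}(V)\ge-C\}
\]
has probability at least $1/2$. By \eqref{eq:add}, on $E$ we have $\mathcal M(V')\le\varsigma(\Phi_{I_2}(V')+C)$, apart from an event of probability $o(1)$.

Given the environment on $I_1\cup I_3$, the event $E$ is independent of $V'$. Let $\mathcal A$ be the event that the conditional probability of $E$ is at least $1/4$. Then $\mathcal A$ depends only on $I_1\cup I_3$, and
\begin{equation}\label{eq:A}
Q(\mathcal A)\ge\tfrac14,\qquad Q\big(\mathcal A,\ \mathcal M>\varsigma(\Phi_{I_2}+C)\big)\to0 .
\end{equation}

\smallskip\noindent\emph{Step 5: the contradiction.}
Take a large $y$ and put $\mathsf p_y=\frac12\mathsf p(\sqrt3(y+1))$. Choose $B\in\N$ with $(1-\mathsf p_y)^{B/8}\le1/5$. Let $\psi=\sum_{i\subset I_2}\psi_i$. By \eqref{eq:local} we can choose $h$ so that eventually
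\[
B\,Q(|\psi-\Phi_{I_2}|>1)\le\min\{\mathsf p_y/2,\ 1/40\}.
\]
In particular $Q(\psi\le-y)\ge\mathsf p_y$ eventually. Let $z=(\lfloor10R\rfloor+1)e_1$. By \eqref{eq:grow} we can choose $J$, depending on $B$ and $h$, so that $B|z|\le w_m$.

Consider the translates $V^l(t,x)=V(t,x+lz)$, $1\le l\le B$. With probability at least $1/8$, at least $B/8$ of them belong to $\mathcal A$. The translates of each ball $\mathcal B_j$ are disjoint. Hence the variables $\psi(V^l)$ are i.i.d., and they are independent of the environment on $I_1\cup I_3$. So with probability at least $1/10$, some $l$ satisfies $V^l\in\mathcal A$ and $\psi(V^l)\le-y$. By \eqref{eq:A}, eventually
\[
Q\Big(\min_{l\le B}\mathcal M(V^l)\le-\varsigma(y-C)\Big)\ge\frac1{20}.
\]
All starting points involved lie in a deterministic ball of radius $Cw_m$. By \eqref{eq:X}, the minimum is at least $-\sigma_m(X_1(z')+C)$ for a deterministic $z'$. Since $\varsigma\ge c\sigma_m$, we obtain $Q(X_1(z')\ge cy-C)\ge1/20$. Here $c$ and $C$ do not depend on $y,B,h,J$. For large $y$ this contradicts \eqref{eq:expX}.
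\end{proof}

\subsection{End of the induction}
\begin{proof}[Proof of \eqref{H2} at scale $n$]
Let first $r\le r_0$. By Lemma~\ref{lem:moment} there are constants $q_0\ge2$ and $C_0$, independent of $\theta$, such that \eqref{H2} holds unless $q\le q_0$ and $u^\theta\le C_0$. In that case, Lemmas~\ref{lem:moment} and~\ref{lem:key} give
\[
\|G-Q[G]\|_{q_0}\le\|G-Q[G]\|_2^{1/q_0}\,\|G-Q[G]\|_{2q_0-2}^{1-1/q_0}\le C\zeta^{1/q_0}\Theta\sigma_n .
\]
We choose $\zeta$ with $C\zeta^{1/q_0}\le\gamma$, and then $\theta$ small.

Now let $r>r_0$. Partition the starting ball into $J\le Ce^{dr}$ sets, each contained in a ball of radius $w_{n/8}$. Divide the weight of the empty path equally among them. This writes $e^{-G/\tau}=\sum_je^{-G_j/\tau}$ with $G_j\in\mathcal C(n,u+Cr,0)$. Thus $G$ is a $1$-Lipschitz function of $(G_j)_j$ for the maximum norm. By the case just proved,
\[
\|G-Q[G]\|_q\le2e\max_j\|G_j-Q[G_j]\|_{q+\log J}\le Cr\gamma q^{3/4}u^\theta\sigma_n .
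\]
Since $r>\theta^{-3}$, we have $Cr\le(\theta r)^2$, and \eqref{H2} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bdd}]
Take the scale $m\in[N,2N)$, and apply the preceding results with $n=16m$. For $k\le N$, \eqref{eq:X} gives
\[
-\sigma_m(X_1(0)+2)\le\min_yD(0,0;k,y)-1\le\Psi_k-k\mu\le D(0,0;k,0).
\]
The theorem follows from \eqref{eq:expX}, \eqref{H1} and Lemma~\ref{lem:p2p}.
\end{proof}

\section{Proof of the main results}\label{sec:main}
\subsection{Reduction to a bounded environment}
We treat the two models together. Let $p\in(0,1)$, $s=s_p\wedge1$ and $0<\vartheta\le s^\alpha/c_2$. Let the potential $\mathsf V$ be either $b\eta$ with $b\in[0,\infty]$ (where $\infty\cdot0=0$), or $b(1-\eta)$ with $b\in[0,b_0]$. Define
\[
F_n=-\vartheta\log\sum_{\pi_0=0}\exp\Big\{-\frac1\vartheta\sum_{t=1}^n\big[(s|\pi_t-\pi_{t-1}|)^\alpha+\mathsf V(t,\pi_t)\big]\Big\},
\]
with no restriction on the jumps. In this section $C$ may also depend on $c_2$ and $b_0$, while all exponents depend only on $d,\alpha$. Let $\epsilon_0=\frac12(\frac12-\chi)$.

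\begin{lem}\label{lem:transfer}
There is $C_1=C_1(d,\alpha)$ such that for all $n\in\N$ and $q\ge2$,
\begin{equation}\label{eq:transfer}
\|F_n-Q[F_n]\|_q+|Q[F_{2n}]-2Q[F_n]|\le Cq^{C_1}n^{\frac12-\epsilon_0}.
\end{equation}
\end{lem}
\begin{proof}
In a given layer, a ball of radius $x/s$ contains no open site with probability at most $e^{-cx^d}$. Use the path through the open sites nearest to the origin for an upper bound on $F_n$, and drop the potential for a lower bound. This gives
\begin{equation}\label{eq:crude}
\|F_n\|_q\le Cnq^{\alpha/d}.
\end{equation}
So we may assume that $N=2n$ is large. Let $k\le N$, $B=N^{\epsilon_0}$ and $L=\lceil N^{3/\alpha}/s\rceil$. Since $\vartheta\le Cs^\alpha$, we have $\vartheta\log^2(NL)\le C\log^2N$.

Let $F_k^B$ be defined with the potential $\mathsf V\wedge B$. Comparing with zero potential, the Gibbs probability of a jump longer than $L$ is at most $CN\exp\{(BN-N^3/2)/\vartheta\}\le1/4$. Forbidding such jumps therefore changes $F_k^B$ by at most $C$. After division by $B$, Theorem~\ref{thm:bdd} applies with $\kappa=s^\alpha/B$ and $\tau=\vartheta/B$. Hence, for some $\mu$ independent of $k$,
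\begin{equation}\label{eq:soft}
\|F_k^B-k\mu\|_q\le CqN^{\frac12-\epsilon_0}.
\end{equation}

It remains to compare $F_k$ with $F_k^B$ when $\mathsf V=b\eta$ and $b>B$. Put $\varrho=B^{1/(3\alpha)}$. Let $\Omega$ be the event that every $(t,x)$ with $t\le N$ and $|x|\le2NL$ is within distance $\varrho/s$ of an open site in its layer. Covering by balls of radius of order $\varrho/s$ shows $Q(\Omega^c)\le N^Ce^{-c\varrho^d}$. We work on $\Omega$, under the Gibbs measure of $F_k^B$.

For $\alpha>1$ we first bound the jumps. As in \cite[Lemma 1]{Nak} we compare with straight lines, but we conclude by bisection. Let $y_t=s|\pi_t-\pi_{t-1}|$, and let $\av_I$ denote the average over a time interval $I$. If all jumps of $\pi$ are at most $L$, its part on $I$ can be replaced by a path with the same endpoints, open interior sites, and scaled jumps at most $\av_I(y)+C\varrho$. Given the rest of $\pi$, the parts with jumps at most $L$ whose energy exceeds that of this competitor by $\varrho^\alpha|I|$ have total probability at most $((3L)^de^{-\varrho^\alpha/\vartheta})^{|I|}$. Compare in the same way the whole path with an open path near the time axis. By a union bound, with Gibbs probability at least $1/2$ all jumps are at most $L$ and
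\[
\av_{(0,k]}(y)\le C\varrho,\qquad\av_I(y^\alpha)^{1/\alpha}\le\av_I(y)+C\varrho\quad\text{for every }I.
\]
Let $\zeta=2^{\epsilon_0/(3\alpha)}>1$, and let $I'\subset I$ be an interval with $\frac13\le|I'|/|I|\le\frac23$. If $\av_{I'}(y)\ge\zeta\av_I(y)$, then strict convexity gives $\av_I(y^\alpha)^{1/\alpha}\ge(1+c)\av_I(y)$, and so $\av_I(y)\le C\varrho$. Thus in all cases $\av_{I'}(y)\le\max\{\zeta\av_I(y),C\varrho\}$. After at most $\lceil\log_2N\rceil$ bisections we get $\max_ty_t\le C\varrho^2$.

Call a path \emph{good} if its jumps are at most $L$ and, in the case $\alpha>1$, also $\max_ty_t\le C\varrho^2$. Good paths have mass at least $1/2$. Move each closed site of a good path to a nearest open site. Each move saves $B$ in potential and adds at most $C\varrho^{2\alpha}\le B/2$ to the cost of the jumps; for $\alpha\le1$ this follows from the subadditivity of $x^\alpha$. Counting preimages,
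\[
\tfrac12e^{-F_k^B/\vartheta}\le e^{-F_k/\vartheta}\big(1+(C\varrho/s)^de^{-B/(2\vartheta)}\big)^N\le2e^{-F_k/\vartheta}.
\]
So $0\le F_k-F_k^B\le C$ on $\Omega$. With \eqref{eq:crude} and the Cauchy--Schwarz inequality,
\[
\|F_k-F_k^B\|_q\le C+CNq^{\alpha/d}Q(\Omega^c)^{1/(2q)}\le Cq^{C_1}.
\]
Combining this with \eqref{eq:soft} for $k=n$ and $k=2n$ proves the lemma.
\end{proof}

For any sequence of random variables satisfying \eqref{eq:transfer}, summation over $n,2n,4n,\dots$ gives
\begin{equation}\label{eq:final}
\Big\|F_n-n\lim_{j\to\infty}\frac{Q[F_{2^jn}]}{2^jn}\Big\|_q\le Cq^{C_1}n^{\frac12-\epsilon_0}\qquad(q\ge2).
\end{equation}
By Markov's inequality, such a moment bound implies a tail bound $C\exp\{-ct^{1/C_1}\}$ on the same scale.

\subsection{FPP Case}
\begin{proof}[Proof of Theorem~\ref{thm:FPP}]
Take $c_2=1$ and $\mathsf V=\infty\cdot\eta$, and let $\vartheta\downarrow0$. Then $F_n$ converges to $(s/s_p)^\alpha T_n(\omega_p)$ almost surely, and in every $L^q$ by \eqref{eq:crude}. Hence this limit satisfies \eqref{eq:transfer} and \eqref{eq:final}. For $p\in[e^{-1},1)$ we have $s=s_p$, and the theorem follows.

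For $p=1$ we use the coupling of \cite{CFNY}. Declare $(t,x)$ open when $\{t\}\times s_p(x+[0,1)^d)$ contains a point of $\omega_1$. This produces the law of $\omega_p$, and $T_n(\omega_p)\to T_n(\omega_1)$ as $p\uparrow1$, almost surely and in every $L^q$. So $T_n(\omega_1)$ also satisfies \eqref{eq:transfer} and \eqref{eq:final}.

Finally let $p<e^{-1}$, so that $s=1$. If $s_p^\alpha\le n^{\epsilon_0/2}$, then \eqref{eq:final} gives the claim with $\epsilon=\epsilon_0/2$. Otherwise use the path through the open sites nearest to the origin. The lattice distance to such a site is at least $j$ with probability at most $p^j$. Therefore
\[
\|T_n(\omega_p)\|_q+n\mu_p\le Cns_p^\alpha q^\alpha p^{1/(2q)}.
\]
Since $n\le s_p^{2\alpha/\epsilon_0}$ and $p=\exp\{-s_p^d\}$, the right side is at most $Cq^{C}$. This completes the proof.
\end{proof}

\subsection{Free energy Case}
\begin{proof}[Proof of Theorem~\ref{thm:FE}]
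Take $\vartheta=s^\alpha/c_2$. Let $\mathsf V=\vartheta|\beta|\eta$ if $\beta\le0$, and $\mathsf V=\vartheta\beta(1-\eta)$ if $0<\beta\le\beta_0$. Then
\[
\log Z_n^{\eta,\beta}=n(\log c_1+\beta_+)-F_n/\vartheta .
\]
Since $s^d\ge1-p$, we have $1/\vartheta\le c_2(1-p)^{-\alpha/d}$. The theorem follows from \eqref{eq:final}.
\end{proof}

\end{document}
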